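\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}[Def]{Remark}
\newtheorem{Ex}[Def]{Example}
\theoremstyle{plain}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Orb}{\mathfrak{O}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Aut}{\mathop{\mathrm{Aut}}\nolimits}
\newcommand{\er}{\varepsilon^{\mathrm{r}}}
\newcommand{\el}{\varepsilon^{\mathrm{l}}}
\newcommand{\bi}{\mathbf{i}}
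\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}

\title[R-matrices and the classification of Schur-Weyl dualities]
{Singularities of normalized R-matrices and the classification of quantum affine Schur-Weyl dualities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the outermost singularity of the normalized $R$-matrix between two arbitrary simple modules over a quantum affine algebra, taken along the orbit of the duality functor, is always accounted for by a generalized quantum affine Schur-Weyl duality. We deduce that every strong duality datum extends to a complete one, and that the complete duality data form a single free orbit of an Artin braid group up to relabeling. As an application, we determine the automorphism group of the Grothendieck ring with its basis of simple modules. It is the extended braid group in untwisted type $\mathsf{ADE}$, and it embeds into the extended braid group in every affine type.
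\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Let $U'_q(\g)$ be a quantum affine algebra of any type, and let $\Cc$ be the Hernandez-Leclerc category of its finite-dimensional modules. This is a rigid monoidal category. Its duality functor $\D$ has infinite order. For simple modules $M$ and $N$, let $\dd(M,N)$ be the sum of the pole orders at $z=1$ of the two normalized $R$-matrices between them.

When $\g$ is of untwisted type $\mathsf{ADE}$ and $M,N$ are fundamental, Fujita~\cite{Fuj22} identified these pole orders with dimensions of extension groups in the derived category of a Dynkin quiver. Under this dictionary $\D$ becomes the shift functor. He also used type $\mathsf{A}$ subquivers to produce generalized quantum affine Schur-Weyl duality functors, in the sense of Kang-Kashiwara-Kim~\cite{KKK18}, onto rigid subcategories of $\Cc$.

The input of such a functor is a family of simple modules with prescribed values of $\dd$. Kashiwara-Kim-Oh-Park~\cite{KKOP24} singled out the families that are compatible with $\D$, called \emph{strong duality data}, and among them the \emph{complete} ones. A complete duality datum $\DD$ cuts out a subcategory $\Cc_\DD$ controlled by a quiver Hecke algebra, and it slices every simple module into layers lying in the categories $\D^k\Cc_\DD$. The basic examples consist of fundamental modules. Further examples are obtained from them by reflections, which define an action of the braid group $\Br$ of a simply-laced Dynkin diagram $\Gamma$ attached to $\g$. We write $\Orb$ for the orbit of one basic example.

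Two questions arise. To what extent do the duality data explain the singularities of $R$-matrices between \emph{arbitrary} simple modules? Are there any duality data, or any symmetries of $\Cc$, beyond those coming from the braid group? We study both by a single method.

\subsection{A separation theorem}
For simple modules $A$ and $B$, we write
$$A\gg B \quad\text{if}\quad \dd(\D^kA,B)=0 \text{ for all } k\ge 1.$$
This holds whenever, for some $\DD\in\Orb$, the layers of $A$ have degrees $\ge0$ and those of $B$ have degrees $<0$. Our first result is the converse.

\begin{Thm}[= Theorem~\ref{Thm:sep} and Corollary~\ref{Cor:minmax}]\label{Thm:i1}
Let $A$ and $B$ be non-trivial simple modules in $\Cc$. Then $A\gg B$ if and only if there is $\DD\in\Orb$ for which all layers of $A$ have degrees $\ge0$ and all layers of $B$ have degrees $<0$. Consequently,
$$\sup\{k\in\Z\mid \dd(\D^kA,B)\neq0\}=1+\inf_{\DD\in\Orb}\bigl(\mathrm{top}_\DD(B)-\mathrm{bot}_\DD(A)\bigr),$$
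where $\mathrm{top}_\DD$ and $\mathrm{bot}_\DD$ are the largest and the smallest degree of a non-trivial layer.
\end{Thm}

Neither module is assumed to be real. The proof is an algorithm that finds $\DD$, and the order of the outermost pole is then computed inside $\Cc_\DD$. One consequence is that $A\otimes B$ has a simple head whenever $A\gg B$, even if both factors are imaginary (Corollary~\ref{Cor:head}). Another is that a simple module $M$ comes from a quiver Hecke algebra through some $\DD\in\Orb$ exactly when $\dd(\D^kM,M)=0$ for all $k\ge2$ (Corollary~\ref{Cor:width}).

\subsection{Classification of duality data}
The separation theorem leads to a complete list of the strong duality data.

\begin{Thm}[= Corollary~\ref{Cor:class} and Theorem~\ref{Thm:torsor}]\label{Thm:i2}
The following hold in every affine type.
\begin{enumerate}
\item Every strong duality datum is a subfamily of a datum in $\Orb$. In particular, its Dynkin diagram is a full subdiagram of $\Gamma$.
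\item Up to relabeling, every complete duality datum belongs to $\Orb$.
\item The group $\Br$ acts simply transitively on $\Orb$, and $\Orb$ is in bijection with the set of bounded monoidal $t$-structures on $\Cc$ (Definition~\ref{Def:t}).
\end{enumerate}
\end{Thm}

\subsection{Symmetries of the Grothendieck ring}
Call an injective homomorphism between Grothendieck rings \emph{based} if it sends classes of simple modules to classes of simple modules. We set
$$\widetilde{\Br}=\Br\rtimes(\Aut(\Gamma)\times\Z/2),$$
where the generator of $\Z/2$ inverts each standard generator of $\Br$.

\begin{Thm}[= Theorem~\ref{Thm:rigid} and Corollary~\ref{Cor:aut}]\label{Thm:i3}
Let $\Cc'$ be the Hernandez-Leclerc category of a second affine type, with diagram $\Gamma'$.
\begin{enumerate}
\item Every based homomorphism $K(\Cc')\to K(\Cc)$ is determined by a datum in $\Orb$, an embedding of $\Gamma'$ into $\Gamma$ as a full subdiagram, and a sign.
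\item The group of based automorphisms of $K(\Cc)$ embeds into $\widetilde{\Br}$. It is equal to $\widetilde{\Br}$ when $\g$ is of untwisted type $\mathsf{ADE}$.
\end{enumerate}
\end{Thm}

Thus, in untwisted type $\mathsf{ADE}$, the braid group is recovered from the tensor product multiplicities alone. Moreover, the subcategories constructed in~\cite{Fuj22} give all the based copies of a type $\mathsf A$ Grothendieck ring, up to these automorphisms (Remark~\ref{Rem:Fujita}).

\subsection{Related works}
Our results are monoidal counterparts of theorems on the $2$-Calabi-Yau categories of Kleinian singularities. There, spherical objects were classified by Ishii-Uehara~\cite{IU05} in type $\mathsf A$ and by Bapat-Deopurkar-Licata~\cite{BDL23} in type $\mathsf{ADE}$. Hara-Wemyss~\cite{HW} classified the objects without negative self-extensions and the bounded $t$-structures. The idea of shortening an object by a sequence of simple tilts comes from these works. Our proof that the braid action is free is modeled on the Garside-theoretic approach to faithfulness of Brav-Thomas~\cite{BT11}, and we claim no originality for that step. We do not use any comparison between $\Cc$ and a triangulated category. The role of morphisms is played by Lemma~\ref{Lem:key}.

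Braid symmetries of the quantum Grothendieck ring preserving its canonical basis were constructed in~\cite{FHOO,KKOPb}. The new point in Theorem~\ref{Thm:i3} is that there are no others. It may be compared with Fraser's conjectural description of the cluster modular groups of Grassmannians~\cite{Fra20}.

\subsection{Remark}
Our method sees the outermost singularity along the $\D$-orbit and says nothing about the inner ones. Those are computed for reachable modules by Cao-Fujita-Murakami~\cite{CFM26}. In particular, we do not settle the conjecture of Hernandez-Leclerc~\cite{HL10} that real simple modules are cluster monomials; see~\cite{Sak26} for the acyclic case. We also do not claim that the automorphisms in Theorem~\ref{Thm:i3} lift to functors.

\subsection{Organization}
Section~\ref{Sec:data} collects the facts we need on $R$-matrices and duality data. The separation theorem is proved in Section~\ref{Sec:sep}. Section~\ref{Sec:class} contains the classification of duality data, and Section~\ref{Sec:ring} treats the Grothendieck ring.

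\subsection{Overall convention}
The base field is the algebraic closure of $\mathbb{C}(q)$. We identify a simple module with its isomorphism class, and we write $\one$ for the trivial module.

\section{Duality data}\label{Sec:data}

In this section, we state the known results used in this paper and derive a few formal consequences.

\subsection{Notation}
Let $\Cc=\Cc^0_\g$ be the Hernandez-Leclerc category of $U_q'(\g)$, as in~\cite{HL10,KKOP24}, and let $\B$ be the set of its simple modules. The Grothendieck ring $K(\Cc)$ is commutative and is generated by the fundamental modules in $\Cc$. We normalize the duality functor $\D$ so that we have an evaluation $M\otimes\D M\to\one$ and a coevaluation $\one\to\D M\otimes M$.

Let $\Gamma$ be the simply-laced Dynkin diagram attached to $\g$ in~\cite{KKOP22}. It is $\mathsf X_n$ for the untwisted simply-laced types $\mathsf X_n^{(1)}$ and for the twisted types $\mathsf X_n^{(r)}$. It is $\mathsf A_{2n-1}$, $\mathsf D_{n+1}$, $\mathsf E_6$, $\mathsf D_4$ for $\mathsf B_n^{(1)}$, $\mathsf C_n^{(1)}$, $\mathsf F_4^{(1)}$, $\mathsf G_2^{(1)}$ respectively.

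Let $I$ be the vertex set of $\Gamma$, and write $i\sim j$ for adjacent vertices. We denote the simple roots by $\alpha_i$, the simple reflections by $s_i$, and the generators of the braid group $\Br$ by $\sigma_i$. Let $w_0$ be the longest element of the Weyl group and $\ell$ its length. Define $i^*$ by $w_0\alpha_i=-\alpha_{i^*}$.

\subsection{Normalized $R$-matrices}
For $M,N\in\B$, let $d_{M,N}(z)$ be the denominator of the normalized $R$-matrix. We define $\dd(M,N)$ to be the order of the zero of $d_{M,N}(z)d_{N,M}(z^{-1})$ at $z=1$. A simple module $M$ is \emph{real} if $M\otimes M$ is simple. When $M\otimes N$ has a simple head, we denote it by $M\nabla N$.

\begin{Prop}[\cite{KKKO15,KKOP20}]\label{Prop:R}
Let $M,N\in\B$.
\begin{enumerate}
\item\label{R1} We have $\dd(M,N)=\dd(N,M)=\dd(\D M,\D N)$, and $\dd(\D^kM,N)=0$ for all but finitely many $k$.
\item\label{R2} If $M\otimes N$ is simple, then $\dd(M,N)=0$. If $\dd(M,N)=0$, then $M\otimes N\cong N\otimes M$.
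\item\label{R3} If $M$ is a composition factor of $M_1\otimes\cdots\otimes M_r$ with $M_k\in\B$, then $\dd(M,N)\le\sum_k\dd(M_k,N)$.
\item\label{R4} Assume that $M$ or $N$ is real. Then $M\otimes N$ has a simple head and a simple socle, and they are non-isomorphic unless $M\otimes N$ is simple. It is simple if $\dd(M,N)=0$, and it has length $2$ if $\dd(M,N)=1$.
\item\label{R5} For non-zero homomorphisms $f\colon X'\otimes M\to X$ and $g\colon Y'\to M\otimes Y$ in $\Cc$, the composition $(f\otimes\mathrm{id}_Y)\circ(\mathrm{id}_{X'}\otimes g)$ is non-zero.
\end{enumerate}
\end{Prop}

\subsection{Strong and complete duality data}
\begin{Def}[\cite{KKOP24}]
A \emph{root module} is a real module $L\in\B$ such that $\dd(\D^kL,L)$ is $1$ for $k=\pm1$ and $0$ otherwise. A \emph{strong duality datum} is a family $\DD=\{L_j\}_{j\in J}$ of root modules such that $\dd(\D^kL_j,L_{j'})=0$ whenever $j\neq j'$ and $k\neq0$. Its diagram has $\dd(L_j,L_{j'})$ edges between $j$ and $j'$.

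Let $\Cc_\DD\subset\Cc$ be the monoidal Serre subcategory generated by $\DD$. We call $\DD$ \emph{complete} if every $M\in\B$ is the head of a product
\begin{equation}\label{Eq:layers}
\cdots\otimes\D M_1\otimes M_0\otimes\D^{-1}M_{-1}\otimes\cdots
\end{equation}
with simple modules $M_k\in\Cc_\DD$, almost all of them trivial.
\end{Def}

In~\cite{KKOP24} the diagram is required to be of finite type $\mathsf{ADE}$. We do not impose this, and it will turn out to be automatic.

Let $\DD=\{L_j\}_{j\in I}$ be a complete duality datum with diagram $\Gamma$. For $i\in I$, its \emph{reflections} $\DD\sigma_i^{\pm1}$ are the families whose $j$-th members are
\begin{equation}\label{Eq:refl}
(\DD\sigma_i)_j=\begin{cases}\D L_i& j=i,\\ L_i\nabla L_j& j\sim i,\\ L_j&\text{otherwise},\end{cases}
\qquad
(\DD\sigma_i^{-1})_j=\begin{cases}\D^{-1}L_i& j=i,\\ L_j\nabla L_i& j\sim i,\\ L_j&\text{otherwise}.\end{cases}
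\end{equation}
By \cite[Sections 5 and 6]{KKOP24}, these two operations are mutually inverse and produce complete duality data with diagram $\Gamma$. We fix a complete duality datum $\DD_0$ coming from a Q-datum, as in \cite[Section 6]{KKOP24}. It consists of fundamental modules. Let $\Orb$ be the set of all data obtained from $\DD_0$ by iterated reflections.

For $\DD\in\Orb$, the Schur-Weyl duality functor $\mathscr F_\DD$ is an exact monoidal functor from the finite-dimensional modules over the quiver Hecke algebra of type $\Gamma$ to $\Cc_\DD$. It sends the one-dimensional module $L(i)$ to $L_i$. It induces a bijection between the simple modules, taken up to grading shift, and those of $\Cc_\DD$ \cite[Section 4]{KKOP24}.

\subsection{PBW parametrization}
Let $\DD\in\Orb$ and let $\bi=(i_1,\ldots,i_\ell)$ be a reduced word for $w_0$. We extend it by $i_{k+\ell}=i_k^*$ and put $\beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$ for $k\ge1$. Then $\beta_1=\alpha_{i_1}$, $\beta_\ell=\alpha_{i_\ell^*}$ and $\beta_{k+\ell}=-\beta_k$.

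For $1\le k\le\ell$, let $S_k$ be the image under $\mathscr F_\DD$ of the cuspidal module of weight $\beta_k$ attached to $\bi$. We extend the definition to all $k\in\Z$ by $S_{k+\ell}=\D S_k$. For a finitely supported sequence $\ba=(a_k)_{k\in\Z}$ of non-negative integers, we put
$$P(\ba)=\cdots\otimes S_2^{\otimes a_2}\otimes S_1^{\otimes a_1}\otimes S_0^{\otimes a_0}\otimes\cdots,$$
and we write $P^{\mathrm{op}}(\ba)$ for the product in the reverse order.

\begin{Thm}[{\cite[Sections 5 and 6]{KKOP24}}, \cite{Lus90,Kato14,McN15}]\label{Thm:PBW}
With the above notation, the following hold.
\begin{enumerate}
\item\label{P1} Each $S_k$ is a root module, and $S_k\gg S_{k'}$ for $k>k'$. If $1\le k\le\ell$ and $\beta_k=\alpha_i$, then $S_k=L_i$.
\item\label{P2} The head $V(\ba)$ of $P(\ba)$ is simple, occurs once in $P(\ba)$, and is isomorphic to the socle of $P^{\mathrm{op}}(\ba)$. The map $\ba\mapsto V(\ba)$ is a bijection onto $\B$. The module $V(\ba)$ lies in $\Cc_\DD$ if and only if $\ba$ is supported in $[1,\ell]$.
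\item\label{P3} The sequence attached to the datum $\DD\sigma_{i_1}$ and the word $(i_2,\ldots,i_{\ell+1})$ is $(S_{k+1})_{k\in\Z}$.
\item\label{P4} Suppose that $\bi$ is changed by a braid move. The modules $S_k$ at the positions $k\in[1,\ell]$ outside the move do not change. The parameter of a simple module of $\Cc_\DD$ changes only at the positions of the move, by
$$(x,y)\mapsto(y,x)\quad\text{or}\quad(x,y,z)\mapsto(y+z-\mu,\ \mu,\ x+y-\mu),\qquad\mu=\min(x,z).$$
\item\label{P5} For $\DD=\DD_0$ and a suitable $\bi$, the $S_k$ are the fundamental modules of $\Cc$.
\end{enumerate}
\end{Thm}

Part \eqref{P4} is the corresponding statement for quiver Hecke algebras, transported by $\mathscr F_\DD$.

\begin{Lem}\label{Lem:braid}
The reflections define a right action of $\Br$ on $\Orb$.
\end{Lem}
\begin{proof}
Let $i\ne j$, and let $w$ be the longest element of $\langle s_i,s_j\rangle$, of length $m$. Choose two reduced words for $w_0$ that differ by the braid move for $w$ in their first $m$ letters. For either word, Theorem~\ref{Thm:PBW}~\eqref{P1} and \eqref{P3} show that the $r$-th member of $\DD\sigma_{i_1}\cdots\sigma_{i_m}$ is the module $S_k$ with $m<k\le m+\ell$ and $\beta_k=w\alpha_r$.

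If $r\notin\{i,j\}$, then $k\le\ell$, and $S_k$ is the same for both words by Theorem~\ref{Thm:PBW}~\eqref{P4}. Otherwise $w\alpha_r=-\alpha_{r'}$ for some $r'\in\{i,j\}$, and $S_k=\D L_{r'}$ for both words.
\end{proof}

\subsection{Layers}
The dual of $P(\ba)$ is $P^{\mathrm{op}}(\ba')$ with $a'_{k+\ell}=a_k$. Hence $\D V(\ba)=V(\ba')$. Cutting $\ba$ into the blocks $[k\ell+1,(k+1)\ell]$, we see that every product~\eqref{Eq:layers} is a quotient of some $P(\ba)$. It therefore has a simple head, and every $M\in\B$ arises in this way from a unique sequence $(M_k)_{k\in\Z}$.

We call $M_k$ the \emph{layer} of $M$ of degree $k$ with respect to $\DD$. It does not depend on $\bi$. We put
$$\B_\DD^{\ge n}=\{M\in\B\mid M_k=\one\text{ for }k<n\},\qquad \B_\DD^{\le n}=\{M\in\B\mid M_k=\one\text{ for }k>n\}.$$
Let $\Delta\in\Br$ be the positive lift of $w_0$. By Theorem~\ref{Thm:PBW}~\eqref{P3}, we have
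\begin{equation}\label{Eq:Delta}
\B^{\ge n}_{\DD\Delta}=\B_\DD^{\ge n+1}=\D\B_\DD^{\ge n},\qquad \B^{\le n}_{\DD\Delta}=\B_\DD^{\le n+1}=\D\B_\DD^{\le n}.
\end{equation}

Let $X=V(\ba)$ be a simple module of $\Cc_\DD$. We set
$$\er_i(X)=a_1\ \text{ for a word with } i_1=i,\qquad \el_i(X)=a_\ell\ \text{ for a word with } i_\ell=i^*.$$
Two reduced words with the same first letter are connected by braid moves that avoid this letter, and similarly for the last letter. So these numbers are well defined by Theorem~\ref{Thm:PBW}~\eqref{P4}.

\begin{Lem}\label{Lem:eps}
Let $\DD=\{L_i\}_{i\in I}\in\Orb$.
\begin{enumerate}
\item\label{E1} Let $X$ and $X'$ be simple modules of $\Cc_\DD$. If $X=X'\nabla L_i$, then $\er_i(X)>0$. If $X=L_i\nabla X'$, then $\el_i(X)>0$. If $X\ne\one$, then $\er_i(X)>0$ for some $i$ and $\el_j(X)>0$ for some $j$.
\item\label{E2} We have $\B^{\ge0}_{\DD\sigma_i}=\{A\in\B_\DD^{\ge0}\mid\er_i(A_0)=0\}$.
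\item\label{E3} Let $(i_1,\ldots,i_m)$ be a reduced word and $\DD'=\DD\sigma_{i_1}\cdots\sigma_{i_m}$. Then $\B_\DD^{\le n}\subset\B_{\DD'}^{\le n}$. Let $B\in\B_\DD^{\le n}$, and let $B'_n$ be its layer of degree $n$ with respect to $\DD'$. If $\el_i(B'_n)>0$, computed for $\DD'$, then $(i_1,\ldots,i_m,i)$ is reduced.
\end{enumerate}
\end{Lem}
\begin{proof}
\eqref{E1} Take a word with $i_1=i$ and write $X'=V(\ba)$. Then $X'\otimes L_i$ is a quotient of $P(\ba)\otimes S_1$, so $\er_i(X)=a_1+1$. The second claim is proved in the same way. The last one holds because a simple module of non-zero weight over a quiver Hecke algebra is a quotient of $N\circ L(i)$ and of $L(j)\circ N'$ for some $i,j$ and some simple modules $N,N'$.

\eqref{E2} This is Theorem~\ref{Thm:PBW}~\eqref{P3} for a word with $i_1=i$.

\eqref{E3} Extend the given word to a reduced word $\bi$ for $w_0$. The parameter of $B$ for $(\DD,\bi)$ is supported in $k\le(n+1)\ell$. By Theorem~\ref{Thm:PBW}~\eqref{P3}, its parameter for $\DD'$ and the word $(i_{m+1},\ldots,i_{m+\ell})$ is supported in $k\le(n+1)\ell-m$. Hence $B\in\B^{\le n}_{\DD'}$, and the last $m$ coordinates of $B'_n$ vanish.

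The last $m$ letters of this word are $i_1^*,\ldots,i_m^*$. If $(i_1,\ldots,i_m,i)$ is not reduced, braid moves among these letters produce a word ending with $i^*$. The last $m$ coordinates stay zero under these moves, so $\el_i(B_n')=0$.
\end{proof}

\section{A separation theorem}\label{Sec:sep}

In this section, we prove Theorem~\ref{Thm:i1}. We first study two modules that are already separated by a datum $\DD=\{L_i\}_{i\in I}\in\Orb$.

\subsection{Separated modules}
\begin{Lem}\label{Lem:sepd}
Let $A\in\B_\DD^{\ge0}$ and $B\in\B_\DD^{\le-1}$.
\begin{enumerate}
\item\label{S1} We have $A\gg B$.
\item\label{S2} The module $A\otimes B$ has a simple head, which occurs once and is isomorphic to the socle of $B\otimes A$. The layers of $A\nabla B$ are those of $A$ in degrees $\ge0$ and those of $B$ in degrees $<0$.
\item\label{S3} The module $A\otimes B$ is simple if and only if $\dd(A,B)=0$.
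\item\label{S4} We have $\dd(A,B)=\dd(\D A_0,B_{-1})$.
\end{enumerate}
\end{Lem}
\begin{proof}
Fix a word and write $A=V(\ba)$ and $B=V(\bb)$. Then $\ba$ is supported in $k\ge1$ and $\bb$ in $k\le0$. Part~\eqref{S1} follows from Theorem~\ref{Thm:PBW}~\eqref{P1} and Proposition~\ref{Prop:R}~\eqref{R3}.

The module $A\otimes B$ is a quotient of $P(\ba+\bb)$, and $B\otimes A$ is a submodule of $P^{\mathrm{op}}(\ba+\bb)$. This gives~\eqref{S2}.

If $\dd(A,B)=0$, then $A\otimes B\cong B\otimes A$. Its head and its socle are then the same simple module, which occurs once, so $A\otimes B$ is simple. With Proposition~\ref{Prop:R}~\eqref{R2}, this proves~\eqref{S3}.

For~\eqref{S4}, write $A=X\nabla A_0$ with $X\in\B_\DD^{\ge1}$. By adjunction, $A_0$ is a submodule of $\D X\otimes A$. We have $\dd(X,B)=\dd(\D X,B)=0$ by~\eqref{S1}. Applying Proposition~\ref{Prop:R}~\eqref{R3} in both directions gives $\dd(A,B)=\dd(A_0,B)$. Similarly, write $B=(\D^{-1}B_{-1})\nabla Y$ with $Y\in\B_\DD^{\le-2}$. Then $\D^{-1}B_{-1}$ is a submodule of $B\otimes\D^{-1}Y$, and we get $\dd(A_0,B)=\dd(A_0,\D^{-1}B_{-1})$.
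\end{proof}

The next lemma is the source of all the singularities that we need.

\begin{Lem}\label{Lem:key}
Let $A\in\B_\DD^{\ge0}$ and $B\in\B_\DD^{\le-1}$. Assume that $\er_i(A_0)>0$ and $\el_i(B_{-1})>0$ for some $i\in I$. Then there are $A'\in\B_\DD^{\ge0}$ and $B'\in\B_\DD^{\le-1}$ with
$$A=A'\nabla L_i,\qquad B=(\D^{-1}L_i)\nabla B',$$
and a homomorphism $h\colon A'\otimes B'\to A\otimes B$ that is neither zero nor surjective. In particular, $\dd(A,B)>0$.
\end{Lem}
\begin{proof}
Take a word with $i_1=i$ and write $A=V(\ba)$. Let $A'$ be the simple module obtained by lowering $a_1$ by one. Then $A'\otimes L_i$ is a quotient of $P(\ba)$, so there is a surjection $f\colon A'\otimes L_i\to A$.

Next take a word with $i_\ell=i^*$, so that $S_0=\D^{-1}L_i$. In the same way we get $B'$ and a surjection $\D^{-1}L_i\otimes B'\to B$. By adjunction, it corresponds to a non-zero map $g\colon B'\to L_i\otimes B$.

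The map $h=(f\otimes\mathrm{id})\circ(\mathrm{id}\otimes g)$ is non-zero by Proposition~\ref{Prop:R}~\eqref{R5}. If it were surjective, we would have $A'\nabla B'=A\nabla B$. Comparing layers by Lemma~\ref{Lem:sepd}~\eqref{S2} would give $A'=A$, which is false. So $A\otimes B$ is not simple, and $\dd(A,B)>0$ by Lemma~\ref{Lem:sepd}~\eqref{S3}.
\end{proof}

\subsection{The algorithm}
For subsets $\cA,\cB\subset\B$, we write $\cA\gg\cB$ if $A\gg B$ for all $A\in\cA$ and $B\in\cB$. The subsets may be infinite.

\begin{Thm}\label{Thm:sep}
Let $\DD\in\Orb$ and $n\ge-1$. Let $\cA\subset\B_\DD^{\ge0}$ and $\cB\subset\B_\DD^{\le n}$ satisfy $\cA\gg\cB$. Then there is a positive braid $p$ of length at most $(n+1)\ell$ such that
$$\cA\subset\B^{\ge0}_{\DD p}\quad\text{and}\quad\cB\subset\B_{\DD p}^{\le-1}.$$
\end{Thm}
\begin{proof}
We use induction on $n$. There is nothing to prove for $n=-1$, so let $n\ge0$. Choose a reduced word $(i_1,\ldots,i_m)$ of maximal length such that
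$$\cA\subset\B_{\DD'}^{\ge0},\qquad\text{where }\DD'=\DD\sigma_{i_1}\cdots\sigma_{i_m}.$$
The empty word is allowed, and $m\le\ell$. It suffices to show that $\cB\subset\B_{\DD'}^{\le n-1}$. From now on, all layers are taken with respect to $\DD'$.

By Lemma~\ref{Lem:eps}~\eqref{E3}, we have $\cB\subset\B_{\DD'}^{\le n}$. Suppose that $B_n\neq\one$ for some $B\in\cB$. By Lemma~\ref{Lem:eps}~\eqref{E1}, there is $i$ with $\el_i(B_n)>0$. By Lemma~\ref{Lem:eps}~\eqref{E3}, the word $(i_1,\ldots,i_m,i)$ is reduced.

By the maximality of $m$, the set $\cA$ is not contained in $\B^{\ge0}_{\DD'\sigma_i}$. So Lemma~\ref{Lem:eps}~\eqref{E2} gives $A\in\cA$ with $\er_i(A_0)>0$. Now Lemma~\ref{Lem:key} applies to $A$ and $\D^{-n-1}B$, and it yields
$$\dd(\D^{n+1}A,B)=\dd(A,\D^{-n-1}B)>0.$$
Since $n+1\ge1$, this contradicts $A\gg B$.
\end{proof}

By~\eqref{Eq:Delta}, any finite subset of $\B$ is contained in $\B^{\ge0}_\DD\cap\B_\DD^{\le n}$ for some $\DD\in\Orb$ and some $n$. Hence any two finite subsets with $\cA\gg\cB$ are separated by a datum in $\Orb$.

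\subsection{Consequences}
For $M\ne\one$, let $\mathrm{top}_\DD(M)$ and $\mathrm{bot}_\DD(M)$ be the largest and the smallest $k$ with $M_k\ne\one$.

\begin{Cor}\label{Cor:minmax}
For non-trivial $A,B\in\B$, we have
$$\sup\{k\mid\dd(\D^kA,B)\ne0\}=1+\inf_{\DD\in\Orb}\bigl(\mathrm{top}_\DD(B)-\mathrm{bot}_\DD(A)\bigr)$$
in $\Z\cup\{-\infty\}$. If this number $k$ is finite and $\DD$ attains the infimum, then
$$\dd(\D^kA,B)=\dd(\D A_b,B_t),\qquad b=\mathrm{bot}_\DD(A),\quad t=\mathrm{top}_\DD(B).$$
\end{Cor}
\begin{proof}
For any $\DD$, apply Lemma~\ref{Lem:sepd}~\eqref{S1} and \eqref{S4} to $\D^{-b}A$ and $\D^{-t-1}B$. We find that $\dd(\D^kA,B)$ vanishes for $k>t-b+1$ and equals $\dd(\D A_b,B_t)$ for $k=t-b+1$.

Conversely, suppose that $\dd(\D^kA,B)=0$ for all $k>n+1$. Then $A\gg\D^{-n-1}B$. Theorem~\ref{Thm:sep} gives a datum for which $b\ge0$ and $t\le n$.
\end{proof}

The number $\dd(\D A_b,B_t)$ is an invariant of two simple modules over the quiver Hecke algebra, namely the one denoted by $\widetilde\Lambda$ in \cite[Section 4]{KKOP24}.

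\begin{Cor}\label{Cor:head}
Let $A,B\in\B$ satisfy $A\gg B$. Then $A\otimes B$ has a simple head, which occurs once and is isomorphic to the socle of $B\otimes A$. Moreover, $A\otimes B$ is simple if and only if $\dd(A,B)=0$.
\end{Cor}
\begin{proof}
Combine Theorem~\ref{Thm:sep} with Lemma~\ref{Lem:sepd}.
\end{proof}

\begin{Cor}\label{Cor:width}
For a finite subset $\mathcal F\subset\B$ and $n\ge0$, the following conditions are equivalent:
\begin{itemize}
\item $\dd(\D^kM,N)=0$ for all $M,N\in\mathcal F$ and all $k\ge n+2$;
\item $\mathcal F\subset\B_\DD^{\ge0}\cap\B_\DD^{\le n}$ for some $\DD\in\Orb$.
\end{itemize}
For $n=0$, the second condition says that $\mathcal F\subset\Cc_\DD$.
\end{Cor}
\begin{proof}
The first condition means $\mathcal F\gg\D^{-n-1}\mathcal F$. So the claim follows from Theorem~\ref{Thm:sep} and Lemma~\ref{Lem:sepd}~\eqref{S1}.
\end{proof}

\section{Classification of duality data}\label{Sec:class}

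In this section, we prove Theorem~\ref{Thm:i2}.

\subsection{Extension to a complete datum}
The hypotheses of the next theorem do not include reality. They are chosen so that they can be checked in the Grothendieck ring, which we do in Section~\ref{Sec:ring}.

\begin{Thm}\label{Thm:extend}
Let $\mathcal F\subset\B$ be a finite subset with the following properties:
\begin{enumerate}
\item[(a)] For $M,N\in\mathcal F$ and $k\ge1$, we have $\dd(\D^kM,N)=0$ unless $k=1$ and $M=N$;
\item[(b)] For $M\in\mathcal F$, the module $M\otimes\D M$ has length $2$.
\end{enumerate}
Then there is a datum in $\Orb$ that has every $M\in\mathcal F$ as a member.
\end{Thm}
\begin{proof}
By (a) and Corollary~\ref{Cor:width}, we have $\mathcal F\subset\Cc_\DD$ for some $\DD\in\Orb$. Choose a reduced word $(i_1,\ldots,i_m)$ of maximal length such that $\mathcal F\subset\B^{\ge0}_{\DD'}$, where $\DD'=\DD\sigma_{i_1}\cdots\sigma_{i_m}$. Then $\mathcal F\subset\Cc_{\DD'}$ by Lemma~\ref{Lem:eps}~\eqref{E3}. We show that $\DD'=\{L'_i\}_{i\in I}$ has the required property. All layers below are taken with respect to $\DD'$.

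Let $M\in\mathcal F$. It is non-trivial by (b), so $\el_i(M)>0$ for some $i$. The word $(i_1,\ldots,i_m,i)$ is then reduced. By maximality and Lemma~\ref{Lem:eps}~\eqref{E2}, there is $N\in\mathcal F$ with $\er_i(N)>0$. Lemma~\ref{Lem:key} for $A=N$ and $B=\D^{-1}M$ gives $\dd(\D N,M)>0$. Hence $N=M$ by (a).

The same lemma gives $A'\in\B_{\DD'}^{\ge0}$ and $B'\in\B_{\DD'}^{\le-1}$ with $M=A'\nabla L_i'$, and a map
$$h\colon A'\otimes B'\to M\otimes\D^{-1}M$$
that is neither zero nor surjective. The target has length $2$ by (b). It has a simple head by Lemma~\ref{Lem:sepd}~\eqref{S2}, and it contains $\one$ through the coevaluation. So $\one$ is its only non-zero proper submodule, and the image of $h$ is $\one$.

Thus $A'\nabla B'=\one$. By Lemma~\ref{Lem:sepd}~\eqref{S2}, all layers of $A'$ are trivial. Therefore $A'=\one$ and $M=L'_i$.
\end{proof}

\begin{Cor}\label{Cor:class}
The following hold.
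\begin{enumerate}
\item Every strong duality datum is a subfamily of a datum in $\Orb$. In particular, every root module is a member of a datum in $\Orb$.
\item A strong duality datum with a given diagram exists if and only if this diagram is isomorphic to a full subdiagram of $\Gamma$.
\item Every complete duality datum belongs to $\Orb$ after relabeling.
\end{enumerate}
\end{Cor}
\begin{proof}
The members of a strong duality datum are pairwise distinct, since $\dd(\D L_j,L_{j'})=\delta_{jj'}$. Each finite subfamily satisfies (a) by definition, and it satisfies (b) by Proposition~\ref{Prop:R}~\eqref{R4}. By Theorem~\ref{Thm:extend}, it has at most $|I|$ members. So the whole family is finite, and (1) follows. Part (2) is immediate from (1).

For (3), let $\DD'$ be complete and contained in $\DD=\{L_i\}_{i\in I}\in\Orb$. Each $L_i$ is the head of a product~\eqref{Eq:layers} with $M_k\in\Cc_{\DD'}\subset\Cc_\DD$. The uniqueness of the layers for $\DD$ gives $L_i=M_0\in\Cc_{\DD'}$. The simple modules of $\Cc_{\DD'}$ are images under $\mathscr F_\DD$ of simple modules whose weights involve only the vertices of $\DD'$. Hence $L_i$ is a member of $\DD'$.
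\end{proof}

\begin{Ex}
The root system of type $\mathsf E_8$ has subsystems of types $\mathsf A_8$ and $\mathsf D_8$. Nevertheless, the category $\Cc$ of type $\mathsf E_8^{(1)}$ has no strong duality datum of either type. Likewise, in type $\mathsf D_4^{(1)}$ there is no strong duality datum of type $4\mathsf A_1$.
\end{Ex}

\subsection{Monoidal $t$-structures}
\begin{Def}\label{Def:t}
A \emph{monoidal $t$-structure} on $\Cc$ is a pair $(\cA,\cB)$ of subsets of $\B$ such that
$$\cA=\{A\in\B\mid\{A\}\gg\cB\},\qquad\cB=\{B\in\B\mid\cA\gg\{B\}\}.$$
It is \emph{bounded} if $\cA\subset\B_{\DD_0}^{\ge-n}$ and $\cB\subset\B_{\DD_0}^{\le n}$ for some $n$.
\end{Def}

\begin{Lem}\label{Lem:t}
For $\DD\in\Orb$, the pair $(\B_\DD^{\ge0},\B_\DD^{\le-1})$ is a bounded monoidal $t$-structure.
\end{Lem}
\begin{proof}
We have $\B_\DD^{\ge0}\gg\B_\DD^{\le-1}$ by Lemma~\ref{Lem:sepd}~\eqref{S1}.

Let $A\notin\B_\DD^{\ge0}$ and put $b=\mathrm{bot}_\DD(A)\le-1$. Choose $i$ with $\er_i(A_b)>0$. Then $\dd(\D^{-b}A,\D^{-1}L_i)>0$ by Lemma~\ref{Lem:key}, so $A\gg\D^{-1}L_i$ fails. Similarly, let $B\notin\B_\DD^{\le-1}$ and put $t=\mathrm{top}_\DD(B)\ge0$. If $\el_i(B_t)>0$, then $\dd(\D^{t+1}L_i,B)>0$, so $L_i\gg B$ fails.

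Finally, by Theorem~\ref{Thm:PBW}~\eqref{P3}, one reflection changes $\mathrm{top}$ and $\mathrm{bot}$ by at most $1$. This gives boundedness.
\end{proof}

\begin{Thm}\label{Thm:torsor}
The map $b\mapsto(\B^{\ge0}_{\DD_0b},\B^{\le-1}_{\DD_0b})$ is a bijection from $\Br$ to the set of bounded monoidal $t$-structures on $\Cc$. In particular, $\Br$ acts simply transitively on $\Orb$. Moreover, $\B^{\ge0}_{\DD_0b'}\subset\B^{\ge0}_{\DD_0b}$ if and only if $b^{-1}b'$ is a positive braid.
\end{Thm}
\begin{proof}
Let $(\cA,\cB)$ be a bounded monoidal $t$-structure. By~\eqref{Eq:Delta} and Theorem~\ref{Thm:sep}, there is $\DD\in\Orb$ with $\cA\subset\B_\DD^{\ge0}$ and $\cB\subset\B_\DD^{\le-1}$. Since $\B_\DD^{\ge0}\gg\B_\DD^{\le-1}$, the definition of a monoidal $t$-structure forces both inclusions to be equalities. So the map is surjective.

For injectivity, we first prove the following claim by induction on the length of $p$, for all $\DD$ at once:
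\begin{equation}\label{Eq:claim}
\text{if $p$ is positive and $\B^{\ge0}_{\DD p}\subset\B^{\ge0}_{\DD\sigma_j}$, then $\sigma_j^{-1}p$ is positive.}
\end{equation}
We have $p\neq1$, because $L_j\in\B^{\ge 0}_{\DD}\setminus\B^{\ge0}_{\DD\sigma_j}$. Write $p=\sigma_ip'$ with $p'$ positive. We may assume that $i\ne j$. By Lemma~\ref{Lem:eps}~\eqref{E2}, every $A\in\B^{\ge0}_{\DD p}$ satisfies $\er_i(A_0)=\er_j(A_0)=0$ with respect to $\DD$.

Suppose that $i\sim j$, and let $(x,y,z)$ be the first three coordinates of $A_0$ for a word beginning with $(i,j,i)$. By Theorem~\ref{Thm:PBW}~\eqref{P4}, we have $x=0$ and $y+z-\min(x,z)=0$. So $x=y=z=0$, and
$$\B^{\ge0}_{\DD p}\subset\B^{\ge0}_{\DD\sigma_i\sigma_j\sigma_i}\subset\B^{\ge0}_{\DD\sigma_i\sigma_j}.$$
Two applications of the induction hypothesis give $p=\sigma_i\sigma_j\sigma_ip''=\sigma_j\sigma_i\sigma_jp''$ with $p''$ positive. If $i$ and $j$ are not adjacent, the same argument gives $p=\sigma_i\sigma_jp''=\sigma_j\sigma_ip''$. This proves~\eqref{Eq:claim}.

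Now suppose that $b$ and $b'$ give the same $t$-structure. For large $n$, the braids $p=\Delta^{2n}b$ and $p'=\Delta^{2n}b'$ are positive. With $\DD=\DD_0\Delta^{-2n}$, we have $\B^{\ge0}_{\DD p}=\B^{\ge0}_{\DD p'}$. By~\eqref{Eq:claim}, if one of $p,p'$ begins with $\sigma_j$, then so does the other. Cancelling this letter and repeating, we get $p=p'$.

It remains to prove the last assertion. If $b^{-1}b'$ is positive, the inclusion follows from Lemma~\ref{Lem:eps}~\eqref{E2}. Conversely, assume the inclusion. Apply Theorem~\ref{Thm:sep} to the datum $\DD_0b$ and the $t$-structure of $\DD_0b'$. We get a positive braid $p$ such that $bp$ and $b'$ give the same $t$-structure. Hence $bp=b'$.
\end{proof}

\section{Symmetries of the Grothendieck ring}\label{Sec:ring}

In this section, we prove Theorem~\ref{Thm:i3}. Let $\Cc'$ be the Hernandez-Leclerc category of a second affine type. We mark the objects attached to it with a prime, and we write $\DD'_0=\{L'_j\}_{j\in I'}$ for its fixed datum.

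\subsection{Based homomorphisms}
Let $\varphi\colon K(\Cc')\to K(\Cc)$ be a based homomorphism. It induces an injection $\B'\to\B$ and preserves the length of a tensor product of simple modules. In particular, such a product is simple if and only if its image is simple.

The ring does not record the order of a tensor product. The next lemma shows how to distinguish a head from a socle all the same.

\begin{Lem}\label{Lem:rank2}
Let $\DD=\{L_i\}_{i\in I}\in\Orb$ and $i\sim j$. The composition factors of $L_i\otimes L_j$ are $X=L_i\nabla L_j$ and $Y=L_j\nabla L_i$. The modules $\D L_i\otimes Y$ and $\D^{-1}L_i\otimes X$ are simple, whereas $\D L_i\otimes X$ and $\D^{-1}L_i\otimes Y$ are not.
\end{Lem}
\begin{proof}
By Lemma~\ref{Lem:eps}~\eqref{E1}, we have $\el_i(X)>0$ and $\er_i(Y)>0$. So $\dd(\D L_i,X)>0$ and $\dd(Y,\D^{-1}L_i)>0$ by Lemma~\ref{Lem:key}.

For a word beginning with $(i,j,i)$, we have $S_1=L_i$ and $S_2=X$. For a word beginning with $(j,i,j)$, we have $S_2=Y$ and $S_3=L_i$. Theorem~\ref{Thm:PBW}~\eqref{P1} then gives $\dd(\D X,L_i)=0$ and $\dd(\D L_i,Y)=0$.

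In particular, $X\ne Y$. Both are composition factors of $L_i\otimes L_j$, which has length $2$. The remaining claims follow from Proposition~\ref{Prop:R}~\eqref{R2} and \eqref{R4}.
\end{proof}

\begin{Thm}\label{Thm:rigid}
For a based homomorphism $\varphi\colon K(\Cc')\to K(\Cc)$, there are a datum $\DD\in\Orb$, an embedding $\iota\colon\Gamma'\to\Gamma$ onto a full subdiagram, and a sign $\epsilon\in\{\pm1\}$ such that
\begin{equation}\label{Eq:phi}
\varphi\bigl(\D^k(\DD'_0b)_j\bigr)=\D^{\epsilon k}\bigl(\DD\,\iota_\epsilon(b)\bigr)_{\iota(j)}
\end{equation}
for all $k\in\Z$, $j\in I'$ and $b\in\Br'$. Here $\iota_\epsilon\colon\Br'\to\Br$ is the homomorphism given by $\sigma_j\mapsto\sigma_{\iota(j)}^\epsilon$. The triple $(\DD,\iota,\epsilon)$ determines $\varphi$.
\end{Thm}
\begin{proof}
\emph{Step 1: the sign.} Put $M_j^{(k)}=\varphi(\D^kL'_j)$ and $M_j=M_j^{(0)}$. These modules are real. The product $M_j^{(k)}\otimes M_j^{(k+1)}$ has length $2$ and has $\one$ as a composition factor. By Proposition~\ref{Prop:R}~\eqref{R4}, the factor $\one$ is its head or its socle. Hence $M_j^{(k+1)}=\D^{\pm1}M_j^{(k)}$. Since $M_j^{(k+1)}\ne M_j^{(k-1)}$, the sign does not depend on $k$. So $M_j^{(k)}=\D^{\epsilon_jk}M_j$ for some $\epsilon_j\in\{\pm1\}$.

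Let $j\sim j'$. Then $M_j^{(k)}\otimes M_{j'}^{(k)}$ is not simple for any $k$. If $\epsilon_j\ne\epsilon_{j'}$, this gives $\dd(\D^{2k}M_j,M_{j'})>0$ for all $k$, which contradicts Proposition~\ref{Prop:R}~\eqref{R1}. As $\Gamma'$ is connected, all the $\epsilon_j$ are equal to a single sign $\epsilon$.

\emph{Step 2: the datum.} For $k\ne0$, the module $\D^kL'_j\otimes L'_{j'}$ is simple unless $k=\pm1$ and $j=j'$, in which case it has length $2$. The same holds for the images under $\varphi$. So the set $\{M_j\}_{j\in I'}$ satisfies conditions (a) and (b) of Theorem~\ref{Thm:extend}.

We obtain $\DD=\{L_i\}_{i\in I}\in\Orb$ and an injection $\iota\colon I'\to I$ with $M_j=L_{\iota(j)}$. In both data, two vertices are adjacent exactly when the product of the corresponding modules is not simple. So $\iota$ identifies $\Gamma'$ with a full subdiagram of $\Gamma$. This proves~\eqref{Eq:phi} for $b=1$.

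\emph{Step 3: reflections.} Assume~\eqref{Eq:phi} for $b$. Write $N'_j=(\DD'_0b)_j$ and $N_j=\varphi(N'_j)$. By~\eqref{Eq:refl}, to pass to $b\sigma_i^{\pm1}$ we only need the images of $\D^k(N'_i\nabla N'_j)$ and $\D^k(N'_j\nabla N'_i)$ for $j\sim i$.

These are the two composition factors of $\D^kN'_i\otimes\D^kN_j'$. By Lemma~\ref{Lem:rank2}, the first is the one whose product with $\D^{k+1}N'_i$ is not simple. Its image is therefore the composition factor of $\D^{\epsilon k}N_i\otimes\D^{\epsilon k}N_j$ whose product with $\D^{\epsilon k+\epsilon}N_i$ is not simple. Using Lemma~\ref{Lem:rank2} in $\Cc$, we get
$$\varphi\bigl(\D^k(N'_i\nabla N'_j)\bigr)=\begin{cases}\D^{k}(N_i\nabla N_j)&\text{if }\epsilon=1,\\ \D^{-k}(N_j\nabla N_i)&\text{if }\epsilon=-1.\end{cases}$$
The other composition factor is sent to the remaining one. This is~\eqref{Eq:phi} for $b\sigma_i^{\pm1}$, so~\eqref{Eq:phi} holds for all $b$.

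\emph{Step 4: uniqueness.} By Theorem~\ref{Thm:PBW}~\eqref{P3} and \eqref{P5}, every fundamental module of $\Cc'$ is a member of some $\DD'_0b$. These modules generate $K(\Cc')$. So~\eqref{Eq:phi} determines $\varphi$.
\end{proof}

The theorem applies in particular to any exact monoidal functor $\Cc'\to\Cc$ that sends distinct simple modules to distinct simple modules. For instance, there is no such functor from type $\mathsf A_8^{(1)}$ or $\mathsf D_8^{(1)}$ to type $\mathsf E_8^{(1)}$.

\subsection{The automorphism group}
\begin{Cor}\label{Cor:aut}
The group $G$ of based automorphisms of $K(\Cc)$ embeds into $\widetilde\Br$. If $\g$ is of untwisted type $\mathsf{ADE}$, then $G\cong\widetilde\Br$.
\end{Cor}
\begin{proof}
Let $\widetilde\Orb$ be the set of complete duality data labeled by $I$ and with diagram $\Gamma$. The group $\Br\rtimes\Aut(\Gamma)$ acts on it from the right, by reflections and relabelings. The action is transitive by Corollary~\ref{Cor:class}. It is free by Theorem~\ref{Thm:torsor}, because a relabeling does not change the $t$-structure.

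Let $\varphi\in G$, and apply Theorem~\ref{Thm:rigid} with $\Cc'=\Cc$. It shows that $\varphi$ permutes $\widetilde\Orb$, commutes with relabelings, and satisfies $\varphi(\DD\sigma_i)=\varphi(\DD)\sigma_i^{\epsilon(\varphi)}$. Define $g_\varphi\in\Br\rtimes\Aut(\Gamma)$ by $\varphi(\DD_0)=\DD_0g_\varphi$. Then $\varphi\mapsto(g_\varphi,\epsilon(\varphi))$ is a homomorphism $G\to\widetilde\Br$. It is injective by the last assertion of Theorem~\ref{Thm:rigid}.

Now let $\g$ be of untwisted type $\mathsf{ADE}$, and write $\DD_0=\{L_i\}_{i\in I}$. By \cite{HL15,KKOPa}, the quantum Grothendieck ring is the bosonic extension of type $\Gamma$. Its generators $f_{i,k}$ correspond to the modules $\D^kL_i$, and its normalized global basis consists of the simple $(q,t)$-characters. At $t=1$, these specialize to the simple classes by~\cite{Nak04}.

This basis is preserved by the diagram automorphisms $f_{i,k}\mapsto f_{\iota(i),k}$, by the anti-automorphism $f_{i,k}\mapsto f_{i,-k}$, and by the braid symmetries, which realize the reflections~\eqref{Eq:refl}; see \cite{KKOPa,KKOPb,FHOO}. Setting $t=1$, we obtain elements of $G$ whose images generate $\widetilde\Br$.
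\end{proof}

\begin{Rem}\label{Rem:Fujita}
Let $\g$ be of untwisted type $\mathsf{ADE}$ and let $\Cc'$ be of type $\mathsf A_{N-1}^{(1)}$. By~\eqref{Eq:phi}, the image of a based homomorphism $K(\Cc')\to K(\Cc)$ depends only on $\DD$ and on the subdiagram $\iota(\Gamma')$. Choose an orientation $Q$ of $\Gamma$ that is monotone on this subdiagram, and call the resulting subquiver $Q'$. By Corollary~\ref{Cor:aut}, an automorphism of $K(\Cc)$ carries $\DD$ to the duality datum of $Q$. The image then becomes the Grothendieck ring of the subcategory that \cite[Section 6.3]{Fuj22} attaches to $Q'\subset Q$. In this sense, the construction given there is exhaustive.
\end{Rem}

\end{document}
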